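# The generic rank of tensors: the Abo–Ottaviani–Peterson conjecture for almost all formats

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all secant varieties of a Segre variety $\mathbb P^{n_1}\times\dots\times\mathbb P^{n_d}$ have the expected dimension whenever the largest $n_i$ is smaller than the sum of the others by an absolute constant. The same holds, with finitely many exceptions, when the three largest factors have comparable dimensions. This proves the Abo–Ottaviani–Peterson conjecture, and determines the generic tensor rank exactly, for a set of formats of density one for every $d\ge3$. It also does so for systems of $d$ qudits, apart from finitely many cases in total.

## 1. Introduction

Let $V=V_1\otimes\dots\otimes V_d$ be a complex tensor space of *format* $(a_1,\dots,a_d)$, where $d\ge 3$, $a_i=\dim V_i$ and $a_1\ge\dots\ge a_d\ge2$. Put
$$n_i=a_i-1,\qquad N=\prod a_i,\qquad \nu=1+\sum n_i .$$
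The secant variety $\sigma_r\subset V$ is the closure of the set of sums of $r$ rank-one tensors. Its dimension is at most $\min(r\nu,N)$. The format is *nondefective* if equality holds for every $r$. A general tensor then has rank $\lceil N/\nu\rceil$.

Secant varieties give a basic stratification of multipartite entanglement, which Holweck, Luque and Thibon [HLT] use in their atlas of four-qubit states. Four qubits are exceptional: there $\sigma_3$ is cut out by two quartic invariants, so it has codimension 2 instead of 1. For larger systems even the number and the dimensions of these strata are conjectural.

**Conjecture** (Abo–Ottaviani–Peterson [AOP]). The only defective formats are

- the unbalanced ones, with $n_1>\prod_{i\ge2}a_i-\sum_{i\ge2}n_i$;
- $(m,m,3)$ with $m$ odd, $(4,4,3)$, and $(m,m,2,2)$.

### Previous results

Strassen [S] and Lickteig [L] settled special families with three factors, including $(m,m,m)$. Catalisano, Geramita and Gimigliano [CGG] proved that $(2,\dots,2)$ is nondefective for $d\ge5$. The conjecture holds for $r\le6$ [AOP], and has been checked by computer for $r\le55$ [VVM]. For $(m,\dots,m)$, the dimension of $\sigma_r$ is determined in [AOP] except for at most $m-1$ values of $r$ near $N/\nu$.

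For arbitrary formats there is an asymptotic bound of Gesmundo [G]. Blomenhofer and Casarotti [BC] obtain the expected dimension when $|r-N/\nu|\ge\nu$. These general bounds leave open the values of $r$ that decide the generic rank. Complete nondefectivity is known for Segre–Veronese varieties with all degrees at least three [ABGO], a class that excludes Segre varieties.

### New results

**Theorem A.** There is an absolute constant $K_0$ such that every format with
$$n_1+K_0\le n_2+\dots+n_d$$
is nondefective.

Without the constant, this inequality is the condition for the hyperdeterminant to exist [GKZ]. Some constant is necessary, as $(m,m,2,2)$ shows.

**Theorem B.** For each $\rho>0$, only finitely many formats with $a_3\ge\rho a_1$ are defective. Here the number of factors is not fixed.

**Theorem C.** Every format with $N\ge50\nu^4$ is nondefective.

**Corollary D.**

1. For each $d\ge3$, the proportion of nondefective formats in $\{2,\dots,M\}^d$ tends to $1$ as $M\to\infty$.
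2. For all but finitely many pairs $(m,d)$ with $m\ge2$ and $d\ge3$, and for every $m\ge2$ when $d\ge17$, the space $(\mathbb C^m)^{\otimes d}$ is nondefective and has generic rank $\big\lceil m^d/(d(m-1)+1)\big\rceil$.
3. In all these nondefective formats, a general tensor of rank $r\le N/\nu-1$ has a unique decomposition into $r$ rank-one tensors.

We do not prove the whole conjecture. Formats with one or two dominant factors that fall outside these hypotheses remain open, as do small formats. The unspecified constants are effective but large. No computer calculation is used.

**Method.** We start from the splitting method [BCS, AOP], which specializes the points so that the problem breaks into independent cells. Its weakness is rounding: some cells receive too many vectors and others too few. We correct this with small configurations of colliding points that move a prescribed number of dimensions from one cell to another. Each cell then has exactly the right count. Each also contains many general rank-one tensors, so the other contributions need only be shown independent, and for that there is room to spare.

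## 2. Cells and gadgets

For a rank-one tensor $x=v_1\otimes\dots\otimes v_d$, in any tensor space, write
$$T_x=\sum_i v_1\otimes\dots\otimes V_i\otimes\dots\otimes v_d .$$
By Terracini's lemma, $\dim\sigma_r$ is the maximum of $\dim(T_{x_1}+\dots+T_{x_r})$. It suffices to treat $r=\lfloor N/\nu\rfloor$ and $r=\lceil N/\nu\rceil$. Fix one of these values, so that $|r\nu-N|<\nu$.

We use three elementary facts.

**(F1)** Let $x_i(\varepsilon)$ be polynomial curves of rank-one tensors with $x_i(0)\neq0$. The limits as $\varepsilon\to0$ of vectors in $\sum T_{x_i(\varepsilon)}$ form a vector space, the *limit space*. It contains every $T_{x_i(0)}$, and its dimension is at most $\dim\sum T_{x_i(\varepsilon)}$ for small $\varepsilon\ne0$. The same holds with fixed subspaces added to the sum.

**(F2)** Adding a general rank-one tensor to a proper subspace increases its dimension.

**(F3)** If $x=\beta\otimes\gamma\otimes z$ and $x'=\beta'\otimes\gamma'\otimes z'$ have rank one, then
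$$\beta\otimes\gamma'\otimes(z-z')\in T_x+T_{x'}.$$

### 2.1 Cells

Group the factors as
$$V=U\otimes W,\qquad U=B\otimes C\otimes Y.$$
Here $B$ and $C$ are single factors, $Y$ is a possibly empty product of factors, and $W$ is a product of factors with $p=\dim W\ge3$. Let $D=\dim U$, and let $t=\dim T_u$ for rank-one $u\in U$.

Choose a product basis $(e_g)$ of $W$. Write $g\sim h$ if $e_g$ and $e_h$ differ in exactly one factor. The resulting graph $\Gamma$ is a Cartesian product of complete graphs and has degree $k=\nu-t$. Number its vertices $1,\dots,p$ along a Hamiltonian cycle.

We call $U\otimes e_g$ the *cell* $g$ and identify it with $U$. A point $u\otimes e_g$ is *located* in cell $g$, and
$$T_{u\otimes e_g}=(T_u\otimes e_g)\oplus\bigoplus_{h\sim g}\mathbb C\,u\otimes e_h. \tag{1}$$
It contributes a *load* of $t$ to its own cell and of $1$ to each neighbouring cell.

We locate $s_g=\lfloor gr/p\rfloor-\lfloor(g-1)r/p\rfloor$ points in cell $g$. The total loads are then $L_g=ts_g+\sum_{h\sim g}s_h$. The loads we want are
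$$D_g=D\quad(g<p),\qquad D_p=D+r\nu-N,$$
because $\sum_g\min(D_g,D)=\min(r\nu,N)$. To obtain them we must move
$$f_j=\sum_{g\le j}(L_g-D_g)$$
units of load from cell $j$ to cell $j+1$. Note that $f_p=0$. We have $|f_j|\le F$, where
$$F=2\nu\ \text{ if $W$ is a single factor},\qquad F=p\nu\ \text{ otherwise}. \tag{2}$$
The second bound follows from $|L_g-r\nu/p|<\nu$ and $|r\nu/p-D|<\nu/p$. For the first, $L_g=(t-1)s_g+r$, so $\sum_{g\le j}L_g$ differs from $jr\nu/p$ by less than $t$.

### 2.2 Gadgets

Fix an integer $\mu\ge2$, and assume $\dim B\ge\mu$ and $\dim C\ge\max(\mu,3)$. Let $g\sim h$. There are two kinds of *gadget from $g$ to $h$*.

An **$m$-cluster**, for $2\le m\le\mu$, consists of the points
$$x_i(\varepsilon)=u_i\otimes(e_g+i\varepsilon e_h),\qquad u_i=\beta_i\otimes\gamma_i\otimes y\qquad(1\le i\le m).$$
The $\beta_i\in B$ are independent, the $\gamma_i\in C$ are independent, and $y\in Y$ has rank one. The *weight* of the cluster is $m(m-1)$.

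A **triple** consists of two points $x_1(\varepsilon),x_2(\varepsilon)$ as above and a *third point*
$$x_3=u_3\otimes e_{g'},\qquad u_3=(\beta_1+\beta_2)\otimes\gamma_3\otimes y.$$
Here $\gamma_1,\gamma_2,\gamma_3$ are independent, $g'\sim g$ and $g'\ne h$. Its weight is $3$.

By (F3), the sum of the tangent spaces of a gadget contains the following *extra vectors* in cell $h$:
$$\beta_i\otimes\gamma_j\otimes y\qquad(i\ne j),$$
where $i,j\le m$ for a cluster and $i,j\le2$ for a triple. A triple has one more extra vector, $(\beta_1+2\beta_2)\otimes\gamma_3\otimes y$, because
$$\sum_{i=1}^2\beta_i\otimes\gamma_3\otimes y\otimes(e_g+i\varepsilon e_h)-u_3\otimes e_g
=\varepsilon\,(\beta_1+2\beta_2)\otimes\gamma_3\otimes y\otimes e_h. \tag{3}$$

The *piece* of a gadget in a cell is the span of the summands (1) of the spaces $T_{x_i(0)}$ in that cell, together with the extra vectors if the cell is $h$. All pieces lie in the limit space.

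**Lemma 1.** For a gadget of weight $w$ from $g$ to $h$, the dimension of each piece equals the load its points contribute to that cell, decreased by $w$ in cell $g$ and increased by $w$ in cell $h$.

*Proof.* For a cluster, let $B'$ and $C'$ be the spans of the $\beta_i$ and the $\gamma_i$. The space $\sum T_{u_i}$ contains $(B'\otimes C+B\otimes C')\otimes y$, of dimension $m(\dim B+\dim C-m)$. The quotient is $\bigoplus_i\beta_i\otimes\gamma_i\otimes(T_y/\mathbb Cy)$. So the piece in cell $g$ has dimension $mt-m(m-1)$.

For a triple, $u_3\in T_{u_1}+T_{u_2}$. The piece in cell $g$ therefore has dimension $2t-2$, against a load of $2t+1$. The piece in cell $g'$ is $T_{u_3}\oplus\langle u_1,u_2\rangle$, since
$$\beta_2\otimes\gamma_2\equiv-\beta_1\otimes\gamma_2\pmod{(\beta_1+\beta_2)\otimes C}. \tag{4}$$

In all remaining cases it suffices to observe that the $u_i$ and the extra vectors are together linearly independent. ∎

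### 2.3 Balancing

To move $|f_j|$ units along the edge $\{j,j+1\}$ in the required direction, first use as many $\mu$-clusters as possible. Move the remainder with $2$-clusters and at most one triple. A remainder of $1$ uses a triple together with a $2$-cluster in the opposite direction. This takes at most $F/(\mu-1)+\mu^2+1$ points.

For a triple from $g$ to $h$, take $g'$ to be the other neighbour of $g$ on the cycle. Each cell then contains at most two third points, and points of at most four triples. It contains at most
$$G=\frac{2F}{\mu-1}+2\mu^2+4$$
gadget points in all.

If $s_g\ge G$ for all $g$, complete the configuration by constant *free points* $u\otimes e_g$, so that $s_g$ points are located in cell $g$. The *core* of cell $g$ is the family consisting of its gadget pieces and the spaces $T_u$ of its free points.

**Proposition 2.** Suppose that $s_g\ge G$ for all $g$. Suppose also that for each cell there is a choice of the defining vectors for which the sum of its core is direct. Then $\dim\sigma_r=\min(r\nu,N)$.

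*Proof.* Directness is an open condition on an irreducible parameter space, so a general choice works for all cells at once.

Besides the core, cell $g$ receives the tensors $u$ of the free points in neighbouring cells. These are general rank-one tensors on which that core does not depend. By Lemma 1, their number plus the dimension of the core is $D_g$. By (F2), the limit space meets cell $g$ in dimension at least $\min(D_g,D)$. Now apply (F1). ∎

## 3. Proof of Theorem C

The next lemma uses the stationarity argument of Ådlandsvik [Å], in the form given in [BC]. We combine it with a Borel-fixed degeneration in order to allow an arbitrary subspace $E$.

**Lemma 3.** Let $U$ be a tensor space of dimension $D$, with tangent spaces of dimension $t$ and largest factor of dimension $m$. Let $E\subset U$ be a subspace and $S\ge0$ an integer such that
$$\dim E+(S+t)t\le D,\qquad \dim E<D\Big(\frac1m-\frac1t\Big).$$
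Then $E+T_{u_1}+\dots+T_{u_S}$ is direct for general rank-one $u_i$.

*Proof.* Put $E_j=E+T_{u_1}+\dots+T_{u_j}$ and $\delta_j=\dim(E_j\cap T_u)$, all points being general. The sequence $\delta_j$ is nondecreasing. For $j<S+t$ we have $E_j\ne U$, so $\delta_j<t$. If the lemma fails, then $\delta_{S-1}\ge1$. Hence for some $j<S+t$,
$$\delta_j=\delta_{j+1}=\delta,\qquad 1\le\delta<t.$$

Consequently $E_{j+1}\cap T_u$ is unchanged when any one of $u_1,\dots,u_{j+1}$ is omitted. Exchanging points one at a time shows that $Z_u=E_j\cap T_u$ is independent of the general tuple $(u_1,\dots,u_j)$. Let $Z$ be the span of the $Z_u$ for general $u$. Then $Z\subset E_j$ for a general tuple.

For $i<j$, the space $Z+T_{u_1}+\dots+T_{u_i}$ lies in a general space of the form $E_j$ that does not involve $u_{i+1}$. It therefore meets $T_{u_{i+1}}$ in dimension at most $\delta$. It follows that
$$\dim Z+j(t-\delta)\le\dim E_j\le\dim E+jt.$$
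Since $j\le(D-\dim E)/t$, we get
$$\operatorname{codim}Z\ \ge\ (t-\delta)\,\frac{D-\dim E}{t}>0. \tag{5}$$

We now bound the codimension from above. Consider the subspaces of dimension $\dim Z$ that meet every $T_u$ in dimension at least $\delta$. They form a closed subset of a Grassmannian, stable under the product of the general linear groups of the factors. It contains $Z$ by semicontinuity. By Borel's fixed point theorem it contains a space $Z'$ spanned by basis tensors, whose index set is closed under decreasing any index.

Let $u$ be the basis tensor with all indices maximal. Then $u\notin Z'$, as $Z'\ne U$. Suppose $Z'$ contains $d_i$ basis tensors that differ from $u$ only in position $i$. Then $\sum d_i\ge\delta$, and $Z'$ contains every basis tensor whose $i$th index is at most $d_i$. If the factors have dimensions $b_i$, this gives $\operatorname{codim}Z\le\prod(b_i-d_i)$.

The function $\prod x_i/\big(1+\sum(x_i-1)\big)$ is nondecreasing in each variable when all $x_i\ge1$. As some $d_i$ is positive,
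$$\operatorname{codim}Z\ \le\ (t-\delta)\,\frac{D(1-1/m)}{t-1}. \tag{6}$$
Together, (5) and (6) give $\dim E\ge D(t-m)/(m(t-1))$, contrary to the hypothesis. ∎

*Proof of Theorem C.* Since $a_i<\nu$ and $N\le2^{\nu-1}$, the hypothesis forces $d\ge5$ and $\nu\ge20$. If $a_1=2$, the result is [CGG].

Otherwise take $C=V_1$, $B=V_2$ and $\mu=2$. Take $W=V_3$ if $a_3\ge3$, and $W=V_3\otimes V_4$ if $a_3=2$. In both cases
$$p\le\nu,\qquad k\ge p/2,\qquad t-a_1\ge p/4,\qquad F\le4\nu,\qquad G\le9\nu .$$
Also $s_g\ge N/(p\nu)-2\ge G$.

Fix a cell. The dimensions of its gadget pieces add up to at most $\nu G+2F\le10\nu^2$, and each is at most $2\nu$. We first make their sum direct.

Let $E',E''\subset U$ have orthogonal projectors $P',P''$. By Schur's lemma, the average of $\operatorname{tr}(P'\phi P''\phi^{-1})$ over $\phi$ in the product of the unitary groups of the factors is $\dim E'\dim E''/D$. If this is less than $1$, then $E'\cap\phi E''=0$ for some $\phi$. Here $D\ge50\nu^3>10\nu^2\cdot2\nu$. So we can translate the gadgets one at a time until their pieces in this cell have a direct sum $E$.

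The neighbouring cells contain at least
$$k\Big(\frac N{p\nu}-2-9\nu\Big)\ge25\nu^3-10\nu^2\ge\nu^2+\nu$$
free points. If our cell has $S$ free points, it follows that
$$\dim E+St\le D_g-\nu^2-\nu\le D-t^2 .$$
Moreover,
$$D\Big(\frac1{a_1}-\frac1t\Big)\ge\frac N{4\nu^2}>10\nu^2\ge\dim E .$$
By Lemma 3 the core is direct, and Proposition 2 applies. ∎

## 4. Two large factors

**Proposition 4.** For each $\eta\in(0,1)$ there is a constant $K=K(\eta)$ with the following property. If $V$ has two factors $B,C$ of dimensions $b,c$ such that
$$b\ge c\ge\eta\nu,\qquad 2b\le\nu-K,$$
then its format is nondefective.

The factors $B$ and $C$ need not be the largest two. Throughout this section $K$, and hence $\nu$, is large in terms of $\eta$. Constants in $O(\cdot)$ depend only on $\eta$. Put
$$s=bc/\nu,\qquad \mu=\lceil16/\eta^2\rceil+1 .$$
Then
$$\eta^2\nu\le s\le\frac\nu4,\qquad c-2s\ge\eta K,\qquad \frac{\nu}{\mu-1}\le\frac s{16}. \tag{7}$$

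### 4.1 A packing lemma

**Lemma 5.** Let $B_i\subset B$ and $C_i\subset C$, for $0\le i\le M\le4\nu$, be general subspaces. Suppose their dimensions are at most $s+2\mu$ for $i=0,1$, and at most $\mu$ for $i\ge2$. If $K$ is large enough, then
$$(B_0\otimes C+B\otimes C_0)+B_1\otimes C_1+\dots+B_M\otimes C_M$$
is a direct sum of these $M+1$ spaces.

*Proof.* It suffices to give one example, and we use coordinate subspaces. By (7), we can span $B_0,B_1$ by disjoint sets of basis vectors, and likewise $C_0,C_1$.

At least $\eta\nu/2-2\mu$ basis vectors of $B$ lie outside $B_0$. At least $\eta K-4\mu$ basis vectors of $C$ lie outside $C_0+C_1$. For large $K$, the corresponding rectangle of matrix positions contains $4\nu$ disjoint $\mu\times\mu$ squares. Place the spaces with $i\ge2$ in these squares. ∎

We call the spaces $B_i\otimes C_i$ with $i\ge2$ *small blocks*.

### 4.2 Three factors

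Let $W$ be the third factor. Then $U=B\otimes C$, $t=b+c-1$, and $\Gamma$ is complete with $p>K$ vertices, which we read modulo $p$. Also $|s_g-s|<2$.

Tangent spaces of rank-one matrices always overlap, so Proposition 2 does not apply directly. The overlap in cell $g$ has dimension $P_g=s_g(s_g-1)$. We pass it on to cell $g+1$ and adjust the gadgets accordingly.

**The configuration.** Put
$$f'_j=f_j-P_j+P_p+3\nu .$$
The numbers $s_g$ differ by at most $1$, so $|P_j-P_p|\le\nu$. By (2), $0\le f'_j\le6\nu$. Also
$$D_h=L_h-P_h+P_{h-1}-f'_h+f'_{h-1}. \tag{8}$$

Write $f'_j=A_j+\omega_j$, with $A_j$ even and $\omega_j\in\{0,1\}$. For each $j$ use

- clusters from $j-1$ to $j+1$ of total weight $A_j$, taking as many $\mu$-clusters as possible and then $2$-clusters;
- if $\omega_j=1$, a triple from $j$ to $j+1$, with its third point in cell $j+2$.

Each cell contains at most $6\nu/(\mu-1)+\mu^2+3\le s_g$ gadget points. Complete with free points, and choose all defining vectors generally.

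Divide the points located in cell $g$ into *groups*. A group is a cluster, the first two points of a triple, a third point, or a free point. Number the groups $\alpha=1,2,\dots$. For the points of group $\alpha$, replace $e_g$ by $e_g+\alpha\varepsilon e_{g+1}$. Inside the gadgets, replace the displacement $i\varepsilon e_h$ by $i\varepsilon^2e_h$.

The extra vectors of all gadgets still lie in the limit space. For (3), this is because the tangent space at the third point contains all of $u_3\otimes W$. In addition, take points $\beta\otimes\gamma$ and $\beta'\otimes\gamma'$ in different groups of cell $g$. Dividing (F3) by $\varepsilon$ shows that the limit space contains the *cross term* $\beta\otimes\gamma'$ in cell $g+1$.

**Counting.** In cell $h$, the limit space thus contains:

1. $B_0\otimes C+B\otimes C_0$, where $B_0,C_0$ are spanned by the vectors of the points located in $h$;
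2. the matrix $u$ of every point located outside $h$, omitting the third point of the triple from $h$ if there is one;
3. the cross terms from cell $h-1$, and the extra vectors of the gadgets directed to $h$.

Item 1 has dimension $ts_h-P_h$. Item 2 lists $r-s_h-\omega_h$ vectors. Item 3 lists $P_{h-1}-A_h+A_{h-1}+\omega_{h-1}$ vectors. Indeed, each ordered pair of distinct points of cell $h-1$ gives one vector in cell $h$, unless both belong to the same cluster. The clusters from $h-2$ give $A_{h-1}$ more, and (3) gives $\omega_{h-1}$ more. By (8), the total is $D_h$.

**Independence.** Let $B_1,C_1$ be spanned by the vectors of the points located in $h-1$, together with all vectors of the triples having a point there. These are the triples from $h-1$ and $h-3$, and neither has a point in $h$. The dimensions of $B_1,C_1$ are at most $s_{h-1}+3\le s+2\mu$.

Assign the vectors of items 2 and 3 as follows.

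- Those arising from the points in $h-1$, or from these two triples, go to $B_1\otimes C_1$.
- Each cluster from $h-2$ gets its own small block. So does each triple with no point in $h$ or $h-1$.
- The triple from $h-2$ has its third point in $h$. By (4), modulo item 1 its vectors $u_1,u_2$ form a basis of the small block $\langle\beta_1\rangle\otimes\langle\gamma_1,\gamma_2\rangle$.

There are at most $s_{h-2}+p\le2\nu$ small blocks. All these subspaces are spanned by disjoint sets of general vectors; for the last triple, use $\beta_1$ and $\beta_1+\beta_2$ as the parameters. So Lemma 5 applies.

Within each block, including $B_1\otimes C_1$, the assigned vectors are independent. This is because the vectors $\gamma$ that occur are independent, and for each such $\gamma$ the vectors of $B$ that accompany it are independent.

Every unassigned vector is a general rank-one matrix whose factors occur nowhere else in the list. By (F2), the list spans a space of dimension $\min(D_h,D)$. Summing over $h$ and applying (F1) proves Proposition 4 for $d=3$.

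### 4.3 Four or more factors

**Choice of $W$.** Let $k_0\ge2$ be an integer that will be fixed below in terms of $\eta$. We then take $K$ large in terms of $\eta$ and $k_0$.

If some factor other than $B,C$ has dimension greater than $k_0$, let $W$ be that factor. Otherwise let $W$ be the product of $k_0$ of the other factors. There are more than $k_0$ of them in that case, since their $n_i$ add up to more than $K$.

In both cases $k\ge k_0$, and $q=\dim Y$ is at least $2$. In the second case $p\le k_0^{k_0}\le K-k_0^2\le q$. So $F\le2q\nu$ in both cases, and (7) gives
$$G\le qs/2,\qquad |s_g-qs|<2 .$$
In particular $s_g\ge G$. Use the configuration of §2.3. By Proposition 2, it remains to make the core of one fixed cell $g$ direct.

**The members of the core.** Each member depends on its own vectors in $B$ and $C$, and on its own rank-one $y\in Y$. The nonzero members are of three types.

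- A *tangent* member involves points located in $g$, at most $\mu$ of them. It is the sum of their spaces $T_u$. For a third point it also includes the plane $\langle u_1,u_2\rangle$.
- A *plain* member is the piece $\langle u_1,\dots,u_m\rangle$ of a cluster located in a neighbouring cell and not directed to $g$. Their dimensions add up to at most $kG$.
- The other members are *special*. They come from clusters directed to $g$, and from triples with no point in $g$. There are at most $G+4k$ of them. Each lies in some $B'\otimes C'\otimes y$ with $\dim B',\dim C'\le\mu$.

**A second degeneration.** Choose a product basis $(e'_j)$ of $Y$, and define its graph $\Gamma'$ as in §2.1. Its degree $k'$ satisfies
$$b+c+k'=\nu-k+1 .$$
Let $\pi$ be the cyclic shift of one coordinate, so that $\pi$ is a permutation with $\pi(j)\sim j$.

Distribute the members of each type among the $q$ vertices of $\Gamma'$, always choosing a vertex whose current total is smallest. We measure tangent members by their number of points, plain members by dimension, and special members by number. Then vertex $j$ receives

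- tangent members with $m_j$ points in total, where $|m_j-s|\le\mu+1$;
- plain members of total dimension at most $ks/2+\mu$;
- at most $(G+4k)/q+1\le3\nu$ special members.

For plain and special members at $j$, put $y=e'_j$. For the $\alpha$th tangent member at $j$, put $y=e'_j+\alpha\varepsilon e'_{\pi(j)}$. By (1) and (F3), the limit of the sum of the core contains the following in $B\otimes C\otimes e'_j$:

1. $B_0\otimes C+B\otimes C_0$, where $B_0,C_0$ are spanned by the vectors of the $m_j$ points at $j$;
2. the matrix $\beta\otimes\gamma$ of each of the $m_{j'}$ points at $j'$, for every $j'\sim j$;
3. the cross terms $\beta\otimes\gamma'$ of points in different tangent members at $\pi^{-1}(j)$;
4. the plain and special members at $j$, and the planes attached to third points at $j$.

If the tangent members at $j$ have $\ell_1,\ell_2,\dots$ points, then
$$\sum_\alpha\ell_\alpha(b+c-\ell_\alpha)-m_j(b+c-m_j)=m_j^2-\sum_\alpha\ell_\alpha^2 .$$
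The left side is the dimension lost by merging them in item 1. The right side is the number of their cross terms. So the total count in these lists, over all $j$, equals the sum of the dimensions of the members of the core. By (F1), it suffices to prove that each list is independent for general vectors in $B$ and $C$.

**Independence.** Fix $j$, and let $B_1,C_1$ be spanned by the vectors of the $m_{\pi^{-1}(j)}$ points at $\pi^{-1}(j)$. Item 3, and the part of item 2 coming from $\pi^{-1}(j)$, consist of distinct basis vectors of $B_1\otimes C_1$. Give each special member its own small block. Do the same for each of the at most two planes, using (4). By Lemma 5, all of these are independent together with item 1.

The remaining vectors are general rank-one matrices whose factors occur nowhere else in the list. By (F2), we need only check that the total count at $j$ is at most $bc$. That count is at most
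$$m_j(b+c-m_j)+m_{\pi^{-1}(j)}^2+k'(s+\mu+1)+\frac{ks}2+O(\nu).$$
Since every $m_j$ is $s+O(1)$, this equals
$$s(b+c+k')+\frac{ks}2+O(\nu)=bc-\frac{ks}2+O(\nu).$$
The implied constant does not depend on $k_0$ or $K$, and $ks\ge k_0\eta^2\nu$. So the count is at most $bc$ once $k_0$ is large enough in terms of $\eta$. This completes the proof of Proposition 4. ∎

## 5. Proofs of the remaining statements

*Theorem A.* The hypothesis gives $2a_1\le\nu+1-K_0$ and $\sum_{i\ge2}n_i\ge\nu/2$. It also makes $\nu$ large when $K_0$ is large.

If $a_2\ge\nu/12$, apply Proposition 4 to $V_1,V_2$ with $\eta=1/12$. Otherwise $n_i\le x:=\nu/12$ for all $i\ge2$. Concavity of the logarithm gives $a_i\ge(1+x)^{n_i/x}$ for these $i$. Hence $N\ge(\nu/12)^6\ge50\nu^4$ for large $\nu$, and Theorem C applies. ∎

*Theorem B.* Only finitely many formats have a given value of $\nu$, so we may assume that $\nu$ is large. We may also assume $\rho\le1$.

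If $a_1\le\nu/4$, Theorem A applies. Otherwise $a_3\ge\rho\nu/4$, and $\nu-2a_2\ge a_3-2$ is large. Apply Proposition 4 to $V_2,V_3$ with $\eta=\rho/4$. ∎

*Corollary D.* (1) A tuple in $\{2,\dots,M\}^d$ which, after ordering, has $a_3<\rho a_1$ must have an entry smaller than $\rho M$. Such tuples have proportion at most $d\rho+o(1)$. Apply Theorem B and let $\rho\to0$.

(2) Finiteness is Theorem B with $\rho=1$. Let $d\ge17$. For $m\ge4$ we have $m^{d-4}\ge50d^4$, and for $m=3$ we have $3^d\ge50(2d+1)^4$. In both cases Theorem C applies. The case $m=2$ is [CGG].

(3) Massarenti and Mella [MM, Theorem 1.5] prove the following. Let $X\subset\mathbb P^{N-1}$ be irreducible and nondegenerate, of dimension $\nu-1$, with nondegenerate Gauss map. If $(r+1)\nu\le N$ and its $(r+1)$st secant variety has the expected dimension, then a general point of its $r$th secant variety has a unique decomposition. Segre varieties are smooth and nonlinear, so their Gauss maps are nondegenerate and this theorem applies. ∎
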